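\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\Sv}{\mathcal S_{v_n}}
\newcommand{\BGL}{B\mathrm{GL}_1}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
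\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\LARGE\bf Surjectivity for Hamiltonian fibrations\\[2pt] in Morava $E$-theory}%
\footnote{{\it MSC 2020:} Primary 53D35; Secondary 53D45, 55N22, 55Q51.
{\it Keywords:} Hamiltonian fibration, equivariant formality, Morava $E$-theory, $v_n$-periodic homotopy theory, Tate construction, Seidel map.}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
Let $(M,\omega)$ be a closed symplectic manifold, and let $E$ be Morava $E$-theory of height $n\geq 1$. We prove that the action of the full Hamiltonian group on the $E$-cochains of $M$ is trivial in $v_n$-periodic homotopy theory. More precisely, the $E$-cohomology of a Hamiltonian fibration depends only on the part of its classifying map of chromatic height less than $n$. When this part is trivial, the $E$-cohomology of the total space surjects onto that of the fiber. This is an analogue, at every positive height, of Kirwan's formality theorem and of the Lalonde--McDuff splitting conjecture. The proof rests on a localization lemma for circle actions on $v_n$-periodic spaces.

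We deduce surjectivity results for complex cobordism and elliptic cohomology. We also show that the lower heights cannot be ignored: at the prime $2$ and every height $n\geq 3$, surjectivity fails over bases of arbitrarily high connectivity.
\end{quote}
}

\section{Introduction}

This article studies how the group $\Ham(M,\omega)$ of a closed connected symplectic manifold acts on the generalized cohomology of $M$. We fix a prime $p$ and work with Morava $E$-theory $E$ of any height $n\geq1$. The central result is Theorem~\ref{thm:main}. It implies that the $E$-cohomology of a Hamiltonian fibration $M\to P\to B$ depends only on the composite
\[
B\longrightarrow B\Ham(M,\omega)\longrightarrow L_{<n}B\Ham(M,\omega).
\]
Here $L_{<n}$ is Bousfield's localization, which keeps the $v_i$-periodic homotopy of a space for $i<n$ and discards it for $i\geq n$. In particular, the restriction map
\begin{equation}\label{eq:restriction}
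E^*(P)\longrightarrow E^*(M)
\end{equation}
is a split surjection whenever this composite is null. For a general fiber bundle one must keep the $v_n$-periodic homotopy as well, so the Hamiltonian condition lowers the height by one. We make no positivity assumption on $M$.

For a Hamiltonian action of a compact connected Lie group $G$, Kirwan \cite{Kir} proved that $H^*_G(M;\Q)$ surjects onto $H^*(M;\Q)$. Harada and Landweber \cite{HL} proved the integral $K$-theory version when $\pi_1(G)$ is torsion-free, and asked for analogues of Kirwan's results in cobordism and elliptic cohomology. Complex-oriented formality theorems for compact Lie groups were obtained by Bai and Pomerleano \cite{BP} and by Pomerleano and Teleman \cite{PT}. For the whole Hamiltonian group, Lalonde and McDuff \cite{LM} conjectured that every Hamiltonian fibration splits in rational cohomology, following the case of the base $S^2$ \cite{LMP,McD}. Abouzaid, McLean and Smith \cite{AMS1} proved splitting over $S^2$ in every complex-oriented theory. This was extended to products of Grassmannians in \cite{BP}, and, for cohomology with field coefficients, to a class of rationally connected bases in \cite{BPX}.

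These extensions rely on rational curves in the base, and our argument needs none. The Lalonde--McDuff conjecture says that the action of $\Ham(M,\omega)$ on the rational cochains of $M$ is trivial in rational, that is $v_0$-periodic, homotopy theory. Theorem~\ref{thm:formality} proves the corresponding statement for $E$-cochains in $v_n$-periodic homotopy theory, for every $n\geq 1$.

The main tool is the localization lemma of Section~\ref{sec:tate}. Let the circle rotate $S^2$, and consider the map $\Omega^2F\to F$ which evaluates a based sphere at the opposite pole. This map is null-homotopic, but not equivariantly so, and for $v_n$-periodic spaces it becomes an equivalence once the Euler class of the circle is inverted. To make sense of inverting this class we use Heuts' theorem \cite{Heu} that $v_n$-periodic spaces are algebras over an operad. On the other hand, holomorphic spheres show that a Hamiltonian fibration splits equivariantly over $\Omega^2F$. This is a family version of the argument of \cite{Sei,LMP}, using the virtual classes of \cite{AMS1,AMS2}. We combine the two facts in Section~\ref{sec:splitting}. The idea that inverting the Euler class trivializes such an action has precedents in characteristic zero, in Goodwillie's theorem on free loop spaces \cite{Goo} and in the proofs of unobstructedness in \cite{KKP}.

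In Section~\ref{sec:formality} we state the results as equivariant formality for the Hamiltonian group, and pass to cobordism and elliptic cohomology. Appendix~\ref{app:virtual} recalls the virtual class, and reduces our families of spheres to the setting of a closed symplectic manifold.

Theorem~\ref{thm:main} does not describe how the cohomology depends on the lower heights. For $n=1$, only the third Postnikov section of $B\Ham(M,\omega)$ matters. One might hope that finitely many homotopy groups suffice at each height, by analogy with the work of Sechin and Semenov \cite{SS} on motives of flag varieties. Proposition~\ref{prop:counter} shows that this is false for $n\geq3$ and $p=2$. We have not been able to decide it at height two.

\section{The periodic localization lemma}\label{sec:tate}

We work with $\infty$-categories, and a \emph{family} over a space $K$ is a functor defined on $K$. We write $X\langle k\rangle$ for the $k$-connected cover of a pointed space, and $\cC$ for the symmetric monoidal $\infty$-category of $T(n)$-local spectra. Tensor products are $T(n)$-localized. The spectrum $E$ is the Morava $E$-theory of a height $n$ formal group over a finite field. It is an even periodic, $K(n)$-local commutative ring, and so lies in $\cC$.

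A symmetric sequence $(\mathcal O_k)_{k\geq1}$ in $\cC$ acts on every presentably symmetric monoidal $\infty$-category $\mathcal D$ under $\cC$ by
\[
Y\longmapsto{\bigoplus}_{k\geq1}(\mathcal O_k\otimes Y^{\otimes k})_{h\Sigma_k}.
\]
This is an action of the composition product, natural in $\mathcal D$, and an \emph{operad} is an algebra for that product (see \cite[\S4.1]{Bra}). It follows that a colimit-preserving symmetric monoidal functor under $\cC$ lifts, together with its right adjoint, to algebras over any operad. These lifts commute with restriction along maps of operads.

Fix a finite $p$-local suspension $V=\Sigma V'$ of type $n+1$, as in \cite[\S3]{Heu}, whose bottom cell has dimension $d\geq n+2$. A space $X$ is \emph{$V$-null} if $\Map_*(V,X)$ is contractible. Let $\mathcal L$ be the $\infty$-category of $d$-connected, $p$-local, $V$-null pointed spaces. Let $\Sv\subset\mathcal L$ consist of those whose $v_i$-periodic homotopy groups vanish for $0\leq i<n$. We use the following results. Part (1) is in \cite{Kuh}, part (2) is in \cite{Bou94,Bou01} and \cite[\S3]{Heu}, part (3) is the main theorem of \cite{EHMM}, and part (4) is in \cite[\S4]{Heu}.

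\begin{theorem}\label{thm:heuts}
\leavevmode
\begin{enumerate}
\item The Bousfield--Kuhn functor $\Phi$, from pointed spaces to $\cC$, preserves finite limits and inverts $v_n$-periodic equivalences. Moreover, $\Phi\Omega^\infty$ is $T(n)$-localization.
\item The inclusion of $\mathcal L$ in $d$-connected pointed spaces has a left adjoint $L$, whose unit is a $v_i$-periodic equivalence for $0\leq i\leq n$. The inclusion $\Sv\subset\mathcal L$ has a right adjoint $R$, whose counit is a $v_n$-periodic equivalence.
\item The functor $\Phi:\Sv\to\cC$ is monadic.
\item The functor from symmetric sequences to endofunctors of $\cC$ is fully faithful, and its image contains the monad of (3).
\end{enumerate}
\end{theorem}

Thus $\Sv$ is the $\infty$-category of algebras in $\cC$ over an operad $\mathbb L$. (It is the spectral Lie operad, but we will not need this.) For a pointed space $X$ we put
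\[
\g(X)=RL(X\langle d\rangle)\in\Sv,\qquad\text{so that}\qquad\Phi\g(X)\simeq\Phi X.
\]
We begin by identifying some spaces on which $\g$ loses no information about maps into units.

\begin{lemma}\label{lem:units}
Let $A$ be an associative algebra in $\cC$. Let $F$ be a $d$-connected pointed space with torsion homotopy groups, whose $v_i$-periodic homotopy groups vanish for $1\leq i<n$. Then $\g$ induces an equivalence
\[
\Map_*(F,\BGL A)\simeq\Map\bigl(\g(F),\g(\BGL A)\bigr).
\]
\end{lemma}

\begin{proof}
Put $X=\BGL A$. Since $V'$ is connected and $T(n)$-acyclic,
\[
\Map_*(V,X)\simeq\Map_*(V',\mathrm{GL}_1A)\simeq\Map_*(V',\Omega^\infty A)\simeq *.
\]
The space of pointed maps from $V$ to the $d$-th Postnikov section of $X$ is discrete, so $X\langle d\rangle$ is also $V$-null. It is $p$-local, and hence lies in $\mathcal L$. By our hypotheses $LF$ lies in $\Sv$, so $\g(F)=LF$. Therefore
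\[
\Map_*(F,X)\simeq\Map_*(F,X\langle d\rangle)\simeq\Map_*(LF,X\langle d\rangle)\simeq\Map(\g(F),\g(X)).\qedhere
\]
\end{proof}

We now bring in the circle. Let $E^h=E^{BS^1}$, so that $\pi_*E^h=E_*[[u]]$, where $u$ is the Euler class of the standard representation. Let $E^t$ be the $T(n)$-localization of $E^h[u^{-1}]$. As an $E$-module, $E^h[u^{-1}]$ is the sum of $E^h$ and the free module on $u^{-1},u^{-2},\dots$. Taking the coefficient of $u^0$ therefore gives an $E$-linear retraction
\begin{equation}\label{eq:retraction}
\rho:E^t\longrightarrow E
\end{equation}
of the unit map. For an object $Y$ of $\cC$ with a circle action, define
\[
\tau Y=E^t\otimes_{E^h}(E\otimes Y)^{hS^1}.
\]
This functor is exact and lax symmetric monoidal. When the action on $Y$ is trivial, there is a natural map $\nu:Y\to\tau Y$.

\begin{lemma}\label{lem:tate}
The functor $\tau$ lifts along $\Phi$ to a functor from objects of $\Sv$ with a circle action to $\Sv$, and $\nu$ lifts with it. For an associative algebra $A$ in $\cC$ with the trivial action, there is a natural equivalence
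\[
\tau\g(\BGL A)\simeq\g(\BGL\tau A),
\]
under which $\nu$ corresponds to the map induced by the algebra map $\nu:A\to\tau A$.
\end{lemma}

\begin{proof}
Consider the colimit-preserving symmetric monoidal functors
\[
\cC^{BS^1}\longrightarrow\Mod_E(\cC)^{BS^1}\longleftarrow\Mod_{E^h}(\cC)\longrightarrow\Mod_{E^t}(\cC)\longleftarrow\cC.
\]
The second exists because $E^h$ is the endomorphism ring of the unit of its target, and its right adjoint takes homotopy fixed points. The functor $\tau$ is obtained by following the arrows which point right, and the right adjoints of those which point left. The map $\nu$ is built from the units of these adjunctions. Hence $\tau$ and $\nu$ lift to algebras over any operad, compatibly with restriction along maps of operads. Taking the operad $\mathbb L$ proves the first assertion.

For a nonunital associative algebra $I$ in $\cC$, let $b(I)$ be the homotopy fiber of $\BGL(\mathbf 1\oplus I)\to\BGL(\mathbf 1)$, where $\mathbf 1$ is the unit of $\cC$. If $I$ has a unit, then $\mathbf 1\oplus I\simeq\mathbf 1\times I$ and $b(I)\simeq\BGL I$. For any unital algebra $A$, subtracting $1$ identifies the identity component of $\mathrm{GL}_1A$ with the zero component of $\Omega^\infty A$, naturally in $A$. By Theorem~\ref{thm:heuts}(1), we obtain a natural equivalence
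\[
\Phi\g(b(I))\simeq\Sigma I.
\]
The functor $I\mapsto\Sigma I$ from nonunital algebras to $\cC$ is monadic. Its monad, $Y\mapsto\Sigma\bigoplus_{k\geq1}(\Sigma^{-1}Y)^{\otimes k}$, is that of a shift $\mathbb A$ of the nonunital associative operad. So $\g\circ b$ is a functor over $\cC$ between two monadic $\infty$-categories, and is therefore restriction along a map of monads (see \cite[\S4.7.3]{Lur}). By Theorem~\ref{thm:heuts}(4), this map comes from a map of operads $\mathbb L\to\mathbb A$. The compatibility established in the first paragraph now gives the second assertion.
\end{proof}

Let the circle rotate the Riemann sphere $S^{\C}$, with base point $\infty$. For a pointed space $F$ with the trivial action, put $\Omega^{\C}F=\Map_*(S^{\C},F)$, and let
\[
\ev_0:\Omega^{\C}F\longrightarrow F
\]
be evaluation at $0$. This map is equivariant. We can now prove the localization lemma.

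\begin{lemma}\label{lem:localization}
Over a space $K$, let $F$ be a family of pointed spaces satisfying the hypotheses of Lemma~\ref{lem:units}, and let $A$ be a family of associative $E$-algebras which are perfect as $E$-modules. Let $f:F\to\BGL A$ be a pointed map of families. Suppose that $f\circ\ev_0$ is null-homotopic as a pointed map of families over $K\times BS^1$. Then the composite
\[
F\xrightarrow{\ f\ }\BGL A\longrightarrow\BGL(E^t\otimes_EA)
\]
is null-homotopic as a pointed map of families over $K$.
\end{lemma}

\begin{proof}
All the constructions above are functorial, so we may apply them to families over $K$. We obtain a commutative diagram
\[
\begin{array}{ccccc}
&&\g(F)&\xrightarrow{\ \g(f)\ }&\g(\BGL A)\\[2pt]
&&\big\downarrow{\scriptstyle\nu}&&\big\downarrow{\scriptstyle\nu}\\[2pt]
\tau\g(\Omega^{\C}F)&\xrightarrow{\ \tau\g(\ev_0)\ }&\tau\g(F)&\xrightarrow{\ \tau\g(f)\ }&\tau\g(\BGL A)
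\end{array}
\]
in which the composite along the bottom row is null by hypothesis.

We claim that $\tau\g(\ev_0)$ is an equivalence. This can be checked at each point of $K$, and after applying $\Phi$. The equivariant cofiber sequence $S^1_+\to S^0\to S^{\C}$ shows that the cofiber of $\Phi(\ev_0)$ is the coinduced object $(\Phi F)^{S^1_+}$. Tensoring this with $E$ and taking homotopy fixed points gives $E\otimes\Phi F$, on which $E^h$ acts through the restriction map $E^h\to E$. Since $u$ acts as zero, $\tau$ annihilates the cofiber, which proves the claim.

It follows that $\tau\g(f)$ is null, and hence so is $\nu\circ\g(f)$. By Lemma~\ref{lem:tate}, the latter is the result of applying $\g$ to the composite $F\to\BGL A\to\BGL\tau A$. Mapping spaces of families are limits over $K$ of the pointwise mapping spaces, so Lemma~\ref{lem:units} shows that this composite is itself null. Finally, the action $E\otimes A\to A$ gives a map of algebras under $A$,
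\[
\tau A\longrightarrow E^t\otimes_{E^h}A^{BS^1}\simeq E^t\otimes_EA,
\]
where the equivalence holds because $A$ is perfect.
\end{proof}

\begin{remark}
The retraction \eqref{eq:retraction} plays the part taken by the Atiyah--Bott lemma in \cite{Kir,HL}: it guarantees that nothing is lost by inverting the Euler class. The step with no classical counterpart is Lemma~\ref{lem:tate}. One can take homotopy fixed points of any space, but one cannot in general invert $u$ on the result. Theorem~\ref{thm:heuts}(4) makes this possible, because it expresses all the structure of a $v_n$-periodic space through multilinear operations.
\end{remark}

\section{Splitting in Morava $E$-theory}\label{sec:splitting}

In this section we prove the main theorem. A \emph{Hamiltonian fibration} is a fiber bundle $P\to B$ over a CW complex, with fiber $M$ and structure group $\Ham(M,\omega)$. The $E$-cochains of its fibers form a local system
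\[
\cH:b\longmapsto E^{P_b}
\]
of perfect $E$-modules on $B$, whose spectrum of sections computes $E^*(P)$. We call the fibration \emph{$E$-split} if $\cH$ is equivalent to a constant local system. In that case $E^*(P)\cong E^*(B\times M)$ as modules over $E^*(B)$, and \eqref{eq:restriction} is a split surjection. The same then holds for Morava $K$-theory $K(n)$, by change of coefficients.

\begin{definition}\label{def:height}
A space $F$ \emph{has height at least $n$} if
\begin{enumerate}
\item[(i)] it is $(n+1)$-connected and $\pi_{n+2}(F)$ is a torsion group, and
\item[(ii)] its $v_i$-periodic homotopy groups vanish for $1\leq i<n$.
\end{enumerate}
\end{definition}

There is no condition on the $v_i$-periodic homotopy for $i\geq n$, and (ii) is empty when $n=1$.

\begin{theorem}\label{thm:main}
Let $P\to B$ be a Hamiltonian fibration, and let $\pi:B\to B'$ be a map whose homotopy fibers have height at least $n$. If two maps $g_0,g_1:X\to B$ satisfy $\pi g_0\simeq\pi g_1$, then
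\[
g_0^*\cH\simeq g_1^*\cH,
\]
and so $E^*(g_0^*P)\cong E^*(g_1^*P)$ as modules over $E^*(X)$. In particular, $g^*P$ is $E$-split whenever $\pi g$ is null-homotopic, and every Hamiltonian fibration over a space of height at least $n$ is $E$-split.
\end{theorem}

The plan is to verify the hypothesis of Lemma~\ref{lem:localization} for the fibers of $\pi$, after modifying them in a way that $E$ cannot detect. The modification uses the following standard facts.

\begin{lemma}\label{lem:acyclic}
If $j:X'\to X$ has $K(n)$-acyclic homotopy fibers, then $j^*$ is fully faithful on local systems of $K(n)$-local $E$-modules. An Eilenberg--Mac\,Lane space $K(\Gamma,m)$ is $K(n)$-acyclic if $m\geq n+2$, or if $m=n+1$ and $\Gamma$ is torsion.
\end{lemma}

\begin{proof}
The stalk of $j_*j^*\cH$ at $x$ is the spectrum of maps from the fiber of $j$ to $\cH_x$, so $\cH\to j_*j^*\cH$ is an equivalence. The second statement is due to Ravenel and Wilson \cite{RW} for finitely generated $\Gamma$, and follows in general by taking filtered colimits.
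\end{proof}

The symplectic geometry enters through the next result. It is a family version of the argument of \cite{LMP,AMS1}. The parameter space and the line bundle are arbitrary.

\begin{theorem}\label{thm:seidel}
Let $\lambda$ be a complex line bundle over a CW complex $Z$, and let $C=\PP(\lambda\oplus\C)$, with its sections $\sigma_0$ and $\sigma_\infty$. If a Hamiltonian fibration $P\to C$ is trivial over each fiber of $C\to Z$, then $\sigma_0^*\cH\simeq\sigma_\infty^*\cH$.
\end{theorem}

\begin{proof}
We may assume that $Z$ is connected. Fix a vertex $z_0$, and write $P_0=\sigma_0^*P$ and $P_\infty=\sigma_\infty^*P$. The vertical tangent bundle of $P$ is complex, so fiberwise Poincar\'e duality identifies homotopy classes of maps $\sigma_0^*\cH\to\sigma_\infty^*\cH$ with elements of $E^0(P_0\times_ZP_\infty)$. A map of local systems is an equivalence if it is one at $z_0$. So we need a class whose restriction to the fiber $M\times M$ over $z_0$ is an invertible correspondence.

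We first reduce to finite $Z$. Over a finite subcomplex containing $z_0$, the group in question is a finitely generated module over the compact local ring $E^0(\mathrm{pt})$, and is therefore compact. The classes that are invertible at $z_0$ form a closed subset, since invertibility in a finite $E^0(\mathrm{pt})$-algebra can be tested modulo the maximal ideal. If all these subsets are nonempty, then so is their inverse limit. The higher derived limits of a system of compact groups vanish, so an element of the inverse limit is a class over $Z$.

Now let $Z$ be finite. Using a classifying map for $\lambda$, embed $Z$ in $\C\PP^m\times\C^k$, and choose an open neighborhood $Y$ which deformation retracts onto $Z$. Then $C$ extends to the K\"ahler manifold $\PP(\mathcal O(1)\oplus\mathcal O)$ over $Y$, and $P$ extends to a Hamiltonian fibration over it, which we may take to be smooth. We keep the names $C$ and $P$ for these extensions. Over a small ball $D$ around $z_0$, choose a holomorphic trivialization $C|_D=D\times\PP^1$ and a symplectic trivialization $P|_D=D\times\PP^1\times M$. After shrinking $D$, we can choose an almost complex structure $J$ on $P$ which makes $P\to C$ holomorphic, is tamed by $\omega$ on the fibers, and is a product over $D$.

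There is a closed $2$-form $\gamma$ on $P$ which restricts to $\omega$ on each fiber \cite[Chapter 6]{MS}. Let $\omega_C$ be the pullback of the K\"ahler form of $C$. Over any compact subset of $Y$, the form $\gamma+\kappa\,\omega_C$ tames $J$ when $\kappa$ is large. Choose a relatively compact open subset $Y'\subset Y$ containing $Z$ and $D$, and let $P'$ be the part of $P$ over $Y'$. By Lemma~\ref{lem:closing}, there is a ball $\Delta$ such that $P'\times\Delta$ is an open almost complex submanifold of a closed symplectic manifold $\widehat P$ with a tame almost complex structure.

Let $a\in H_2(P'\times\Delta)$ be the class of the sphere $\{z_0\}\times\PP^1\times\{\mathrm{pt}\}$ in the chosen trivialization. Let $\cM$ be the compact space of stable genus zero maps to $\widehat P$ with two marked points, in the image of the class $a$. Let $\cU\subset\cM$ be the open subset of maps that land in $P'\times\Delta$ and represent $a$ there. The projection of such a map to the K\"ahler manifold $Y'\times\Delta$ is holomorphic and has zero area, so it is constant. Evaluation at the marked points thus gives a map
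\[
\ev:\cU\longrightarrow N=(P'\times_{Y'}P')\times\Delta
\]
to an almost complex manifold, and this map is proper by Gromov compactness.

We can describe $\cU$ completely over $D\times\Delta$. A stable map there lies in a copy of $\PP^1\times M$ with a product almost complex structure. Integrating $\omega_C$ shows that its projection to $\PP^1$ has degree one. Integrating $\gamma$ then shows that its projection to $M$ has zero area, and so is constant. Hence, if its marked points have distinct images, it is a sphere $\PP^1\times\{x\}$. Such a sphere is embedded and has trivial normal bundle, so it is regular. The map $\ev$ identifies these curves with the locus where the two $\PP^1$-coordinates differ and the two $M$-coordinates agree.

Choose a compact codimension zero submanifold $N_1\subset N$ whose interior contains $(P_0\times_ZP_\infty)\times\{0\}$. Since $\ev$ is proper, it extends to a continuous map $h:\cM\to N_1/\partial N_1$, sending the complement of $\ev^{-1}(N_1)$ to the base point. Let $\xi\in E^0(N_1)$ be Poincar\'e dual to the class $h_*[\cM]$ of Theorem~\ref{thm:virtual}. Let $N_2\subset N_1$ be a small compact tubular neighborhood of the fiber $M\times M$ over $z_0$. The restriction of $\xi$ to $N_2$ is dual to the image of $h_*[\cM]$ in $N_2/\partial N_2$, to which only the regular spheres above contribute. By Theorem~\ref{thm:virtual},
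\[
\xi|_{M\times M}=\delta_!(\epsilon),
\]
where $\delta$ is the diagonal embedding and $\epsilon\in E^0(M)$ is a unit. This correspondence acts as multiplication by $\epsilon$, so the restriction of $\xi$ to $P_0\times_ZP_\infty$ is the class we need.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:main}:}
Form the homotopy pullback $\mathcal F=X\times_{B'}B$ along $\pi g_0$, with projections $r:\mathcal F\to X$ and $q:\mathcal F\to B$. The map $g_0$ gives a section of $r$, and so $\mathcal F$ is the total space of a family of pointed spaces $F_x$ of height at least $n$. The map $g_1$, together with the homotopy, gives a second section. Put $\cH_0=g_0^*\cH$. It suffices to prove that
\begin{equation}\label{eq:goal}
r^*\cH_0\simeq q^*\cH,
\end{equation}
since we can then pull back along the second section.

Let $F'_x$ be the homotopy fiber of the rationalization map of $F_x\langle d+1\rangle$. It is $d$-connected and has torsion homotopy groups, and $F'_x\to F_x$ is a $v_i$-periodic equivalence for all $i\geq1$. Thus $F'_x$ satisfies the hypotheses of Lemma~\ref{lem:units}. The fiber of $F'_x\to F_x\langle d+1\rangle$ is a connected rational loop space, so it is $K(n)$-acyclic. The fiber of $F_x\langle d+1\rangle\to F_x$ is a finite tower with layers $K(\pi_iF_x,i-1)$ for $n+2\leq i\leq d+1$. These are $K(n)$-acyclic by Definition~\ref{def:height}(i) and Lemma~\ref{lem:acyclic}. By the same lemma, it is enough to prove \eqref{eq:goal} after replacing each $F_x$ by $F'_x$. We make this replacement.

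Let $A=\End_E(\cH_0)$, a family of $E$-algebras over $X$. The local system $q^*\cH$ agrees with $\cH_0$ along the base section, and so it is classified by a pointed map of families
\[
f:F\longrightarrow\BGL A.
\]
A pointed null-homotopy of $f$ is the same as an equivalence \eqref{eq:goal} which is the identity along the base section.

Let $Z$ be the total space of the family $\Omega^{\C}F$ over $X\times BS^1$. Let $t:Z\to X\times BS^1$ be the projection, and $s$ the section of constant spheres. The universal line bundle on $BS^1$ gives a sphere bundle $C\to Z$ as in Theorem~\ref{thm:seidel}, with an evaluation map $e:C\to\mathcal F$. The Hamiltonian fibration $(qe)^*P$ is trivial over each fiber of $C$, because the spaces $F_x$ are $2$-connected. Along $\sigma_\infty$ the map $e$ lands in the base section, and along $\sigma_0$ it is $\ev_0$. Theorem~\ref{thm:seidel} therefore gives an equivalence
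\[
\theta:t^*\cH_0\longrightarrow(q\circ\ev_0)^*\cH
\]
over $Z$, where we also write $\cH_0$ for its pullback to $X\times BS^1$. Its restriction $s^*\theta$ is an automorphism of $\cH_0$. Replacing $\theta$ by $\theta\circ t^*(s^*\theta)^{-1}$, we may assume that this automorphism is the identity. Then $\theta$ is a pointed null-homotopy of $f\circ\ev_0$ over $X\times BS^1$.

By Lemma~\ref{lem:localization}, the map $f$ becomes null after extending scalars to $E^t$. Since our local systems are perfect, this means that
\[
E^t\otimes_E\Hom_E(r^*\cH_0,q^*\cH)
\]
has a section over $\mathcal F$ which equals $1\otimes\mathrm{id}$ along the base section. Applying the retraction $\rho$ of \eqref{eq:retraction}, we obtain a map $r^*\cH_0\to q^*\cH$ which is the identity along the base section. The spaces $F_x$ are connected, so this map is an equivalence, proving \eqref{eq:goal}. The last assertions of the theorem follow by taking $g_0$ to be constant, and then $B'$ to be a point.
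\hfill$\Box$

\begin{remark}
We used the Hamiltonian condition only to obtain the closed form $\gamma$. By Thurston's construction \cite[Chapter 6]{MS}, such a form exists whenever the fiberwise symplectic class extends to the total space. Theorem~\ref{thm:main} therefore holds for all symplectic fibrations with this property. These include smooth projective morphisms with connected fibers and arbitrary monodromy.
\end{remark}

\section{Equivariant formality}\label{sec:formality}

We now apply Theorem~\ref{thm:main} to the universal Hamiltonian fibration. Fix an $(n+2)$-connected suspension $W$ of a finite $p$-local complex of type $n$, and write $L_{<n}$ for nullification with respect to $W$. By Bousfield's theorem (see \cite{Bou94,Bou01} and \cite[\S3]{Heu}), the map $X\to L_{<n}X$ is a $v_i$-periodic equivalence for $i<n$, and $L_{<n}X$ has no $v_i$-periodic homotopy for $i\geq n$. This map is built by attaching cells of dimension at least $n+4$, so its homotopy fiber is $(n+2)$-connected. The fiber therefore has height at least $n$, and its map to $X$ is a $v_i$-periodic equivalence for all $i\geq n$.

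Let $G=\Ham(M,\omega)$, and let $G_{\geq n}\to G$ be the loop map of the homotopy fiber of $BG\to L_{<n}BG$. Equivariant cohomology below is defined by the Borel construction.

\begin{theorem}\label{thm:formality}
Let $(M,\omega)$ be a closed connected symplectic manifold, and let $n\geq1$.
\begin{enumerate}
\item If the classifying maps of two Hamiltonian fibrations over $X$ become homotopic in $L_{<n}BG$, then the $E$-cohomologies of their total spaces are isomorphic as $E^*(X)$-modules.
\item The space $M$ is equivariantly formal for $G_{\geq n}$. That is,
\[
E^*_{G_{\geq n}}(M)\cong E^*(BG_{\geq n}\times M)
\]
as modules over $E^*(BG_{\geq n})$, and the forgetful map to $E^*(M)$ is a split surjection.
\item The action map $BG\to B\Aut_E(E^M)$ becomes null-homotopic in $\Sv$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (1) and (2) are Theorem~\ref{thm:main} for the map $BG\to L_{<n}BG$ and for its fiber. Since the fibration over $BG_{\geq n}$ is $E$-split, the composite $BG_{\geq n}\to BG\to B\Aut_E(E^M)$ is null. The first of these maps is a $v_n$-periodic equivalence, so $\g$ inverts it. This gives (3).
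\end{proof}

When $n=1$, we may replace $L_{<n}BG$ in part (1) by the third Postnikov section of $BG$, since every $3$-connected space has height at least $1$.

Over a finite complex we can pass to other cohomology theories. Let $I_k=(p,v_1,\dots,v_{k-1})$. A $p$-local Landweber exact theory $h$ has \emph{height at most $n$} if $h^*(\mathrm{pt})/I_{n+1}=0$. For example, Landweber exact elliptic cohomology theories have height at most $2$.

\begin{corollary}\label{cor:cobordism}
Let $P\to X$ be a Hamiltonian fibration over a finite connected complex, whose classifying map becomes null in $L_{<n}BG$. Then every class in $MU^*(M)_{(p)}$ extends to $P$ after multiplication by a power of $v_n$. Moreover, $h^*(P)\to h^*(M)$ is surjective for every $p$-local Landweber exact theory $h$ of height at most $n$.
\end{corollary}

\begin{proof}
The cokernel $Q$ of $MU^*(P)_{(p)}\to MU^*(M)_{(p)}$ is a finitely presented comodule. By Landweber's theorems \cite{Lan}, it has a finite filtration whose quotients are shifts of modules $MU^*_{(p)}/I_k$. For Landweber exact $h$, the cokernel in $h$-theory is $Q\otimes_{MU^*}h^*(\mathrm{pt})$, and it is filtered by the modules $h^*(\mathrm{pt})/I_k$. For $h=E$ the cokernel vanishes by Theorem~\ref{thm:main}, so every $k$ that occurs exceeds $n$. Both assertions follow.
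\end{proof}

\begin{example}
Theorem~\ref{thm:main} fails for smooth bundles. Let $p$ be odd, and take for $W$ a generalized Moore complex of type $n$ \cite{HoS}, suspended so that its top cell has even dimension $2k$. Since $L_{<n}W$ is contractible, $W$ has height at least $n$. The collapse map $W\to S^{2k}$ is nonzero in reduced $K(n)$-cohomology. Hence the pullback of the unit tangent bundle of $S^{2k}$ has nonzero Euler class in $E^*(W)$. By the Gysin sequence, the generator of $\widetilde E^*(S^{2k-1})$ does not extend to the total space.

For an arbitrary bundle with compact manifold fibers, the proof of Lemma~\ref{lem:units} shows that the target $B\Aut_E(E^M)$ is $V$-null, where $V$ has type $n+1$. The local system $\cH$ thus factors through the nullification with respect to $V$. This is the sense in which Theorem~\ref{thm:formality} gains exactly one height.
\end{example}

We finish by showing that condition (ii) of Definition~\ref{def:height} cannot be traded for connectivity. The obstruction below is the next one after the class $W_7$, which Kriz and Sati \cite{KS} use to obstruct $K(2)$-orientations.

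\begin{proposition}\label{prop:counter}
Let $p=2$. For every $k$ there is a Hamiltonian fibration over a finite $k$-connected complex for which \eqref{eq:restriction} fails to be surjective at every height $n\geq3$.
\end{proposition}

\begin{proof}
By the proof of Corollary~\ref{cor:cobordism}, surjectivity at any height $n\geq3$ implies surjectivity at height $3$. So let $E$ have height $3$, and assume $k\geq7$.

Let $\zeta$ be the real regular representation of $\Gamma=(\Z/2)^4$. Its total Stiefel--Whitney class is $\prod_\chi(1+\chi)$, where $\chi$ runs over $H^1(B\Gamma;\Z/2)$. The nonconstant terms are the Dickson invariants, of degrees $8$, $12$, $14$ and $15$. In particular $w_1=w_2=w_4=0$. Since $H^4(B\Gamma;\Z)$ is killed by $2$, it injects into mod $2$ cohomology, and so $\frac{p_1}{2}(\zeta)=0$. Thus $\zeta$ lifts to $B\mathrm{String}=BO\langle7\rangle$. The Milnor primitive $Q_3$ acts on its Thom class $U$ by
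\[
Q_3U=\Bigl({\sum}_\chi\chi^{15}\Bigr)U.
\]
This polynomial is nonzero: evaluating its four variables on a basis of $\mathbb F_{16}$ over $\mathbb F_2$ gives $\sum_{x\in\mathbb F_{16}}x^{15}=1$. As $Q_3$ is the first differential in the Atiyah--Hirzebruch spectral sequence for $K(3)$ \cite{Yag}, the bundle $\zeta$ is not $K(3)$-orientable. Hence the universal bundle over $BO\langle7\rangle$ is not $E$-orientable.

By Lemma~\ref{lem:acyclic}, the fiber of $BO\langle k\rangle\to BO\langle7\rangle$ is $K(3)$-acyclic, so the universal bundle over $BO\langle k\rangle$ is not $E$-orientable either. By the compactness argument in the proof of Theorem~\ref{thm:seidel}, orientability already fails over some finite $k$-connected skeleton $B$. Represent the restricted bundle by an oriented bundle $\eta$ of rank $2m$.

Let $\varpi:P\to B$ be the bundle of orthogonal complex structures on $\eta$ compatible with its orientation. Its fiber $M=SO(2m)/U(m)$ is a coadjoint orbit of $SO(2m)$, so this is a Hamiltonian fibration. The bundle $\varpi^*\eta$ is complex and has a Thom class $U'$ in $E$-theory. If the class of a point in $M$ extended to a class $x\in E^*(P)$, then the fiber integral $\varpi_!(xU')$ would be a Thom class for $\eta$. This is a contradiction.
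\end{proof}

\appendix

\section{Virtual classes in families}\label{app:virtual}

We use the virtual fundamental class of Abouzaid, McLean and Smith in the following form. See \cite{AMS1,AMS2} for the construction in $K(n)$-local complex-oriented theories, and \cite[\S2.1]{HS} for an account with tame almost complex structures.

\begin{theorem}\label{thm:virtual}
Let $X$ be a closed symplectic manifold with a tame almost complex structure. Let $\cM$ be the space of stable genus zero maps to $X$ with two marked points, in a fixed homology class. To every continuous map $h$ from $\cM$ to a finite pointed complex $Y$ one can assign a class $h_*[\cM]\in\widetilde E_0(Y)$, naturally in $Y$, with the following property. Suppose that $\cU\subset\cM$ is an open set consisting of regular embedded spheres, and that $h$ sends the complement of a compact subset of $\cU$ to the base point. Then $h_*[\cM]$ is the image under $h$ of a locally finite $E$-fundamental class of the manifold $\cU$.
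\end{theorem}

We recall how this class arises. A global Kuranishi chart presents $\cM$ as $s^{-1}(0)/H$. Here $H$ is a compact Lie group acting with finite stabilizers on a manifold $\mathcal T$, and $s$ is an equivariant section of a vector bundle. The virtual tangent bundle of the chart is stably complex. The pullback of the Thom class by $s$ is Poincar\'e dual to a class in the $K(n)$-localized $E$-homology of the Borel construction of any invariant neighborhood of $s^{-1}(0)$. The map $h$ extends to such a neighborhood, and $h_*[\cM]$ is the pushforward of this class. Over $\cU$ the group acts freely and $s$ is transverse to zero, so the construction there reduces to Poincar\'e duality on a manifold.

The total space in the proof of Theorem~\ref{thm:seidel} is not closed. The following lemma, a variant of Tischler's embedding argument \cite{Tis}, allows us to apply Theorem~\ref{thm:virtual} as it stands.

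\begin{lemma}\label{lem:closing}
Let $(X,\Omega)$ be a symplectic manifold with a tame almost complex structure $J$, and let $X'\subset X$ be open and relatively compact. Then, for some open ball $\Delta\subset\C^k$, the product $(X'\times\Delta,\,J\oplus i)$ is an open submanifold of a closed symplectic manifold with a tame almost complex structure.
\end{lemma}

\begin{proof}
Let $X_0\subset X$ be a compact codimension zero submanifold whose interior contains the closure of $X'$. We first find a closed symplectic manifold $(Q,\omega_Q)$ and a smooth map $j:X_0\to Q$ such that $j^*[\omega_Q]=[\Omega]$, and $j^*TQ$ is stably isomorphic to $TX_0$ as a complex bundle.

Choose integral classes $c_1,\dots,c_l$ consisting of a basis of $H^2(X_0;\R)$ and its negative, so that every real class is a combination of them with positive coefficients. Let $j_1:X_0\to Q_1=(\C\PP^m)^l$ classify them. Next, choose a map from $X_0$ to a complex Grassmannian $\mathrm{Gr}$ classifying the stable class of $TX_0-j_1^*TQ_1$. Choose a bundle $\eta$ on $\mathrm{Gr}$ such that $T\mathrm{Gr}\oplus\eta$ is stably isomorphic to the tautological bundle. The manifold $Q_2=\PP(\eta\oplus\C)$ has a symplectic form taming its natural almost complex structure \cite[Chapter 6]{MS}. Composing with its zero section gives $j_2:X_0\to Q_2$, with $j_2^*TQ_2$ stably isomorphic to $TX_0-j_1^*TQ_1$. Put $Q=Q_1\times Q_2$ and $j=(j_1,j_2)$, and rescale the factors of $Q_1$ so that $j^*[\omega_Q]=[\Omega]$.

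We can now write
\[
\Omega-j^*\omega_Q={\sum}_{i=1}^{r}dx_i\wedge dy_i
\]
for smooth functions $x_i$ and $y_i$ on $X_0$. By adding pairs with $y_i=0$, we may assume that $(x_1,\dots,x_r)$ is an embedding. Then $(j,x,y)$ embeds $X_0$ symplectically in the product of $Q$ with a cube in $\R^{2r}$, and hence in $\widehat X=Q\times T^{2r}$ for a large symplectic torus. The normal bundle is stably trivial, and becomes trivial after we increase $r$. By the symplectic neighborhood theorem, a neighborhood of the closure of $X'\times\Delta$ embeds in $\widehat X$ as an open symplectic submanifold, provided that $\Delta$ is small. Since the space of tame complex structures on a symplectic vector space is contractible, $J\oplus i$ extends from this closure to a tame structure on $\widehat X$.
\end{proof}

\end{document}
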